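\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
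\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Heights of Noether--Lefschetz loci]{Heights of Noether--Lefschetz loci and divisors on the reductions of varieties over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Picard number of a smooth projective variety over a number field may increase modulo a prime. We prove that the product of the norms of the primes at which a new divisor class of degree at most $T$ appears is at most $\exp(T^C)$. This is optimal up to the value of $C$. More generally, in every smooth projective family over a number field, the Noether--Lefschetz loci have degree and logarithmic height bounded by a power of the degree of the divisors that define them. Bounds of this shape were known for families governed by modular forms, while the general method through Hilbert schemes loses an exponential. The proof uses Manin's differential equation to describe divisor classes of all degrees by a bounded number of parameters.
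\end{abstract}
\maketitle

\section{Introduction}
\subsection{Noether--Lefschetz loci and their arithmetic complexity}
Let $X$ be a smooth, geometrically connected, projective variety of dimension at least $2$ over a number field $L$. Fix a projective embedding and a smooth projective model over an open subset of $\Spec\cO_L$. For a place $v$ in this open subset, specialization embeds $\NS(X_{\bar L})_\bQ$ in $\NS(X_{\bar k_v})_\bQ$. We call a divisor on $X_{\bar k_v}$ \emph{exceptional} if its class is not in the image. Such divisors should be common: by the Tate conjecture, a surface whose transcendental lattice has odd rank has them at every place. On the other hand, divisors of bounded degree form a bounded family, so the set
\[
\Sigma_X(T)=\{v: X_{\bar k_v}\text{ has an effective exceptional divisor of degree at most }T\}
\]
is finite for every $T$. This finiteness is used, for instance, to construct rational curves on K3 surfaces \cite{LL}.

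The set $\Sigma_X(T)$ is the Noether--Lefschetz locus of a family whose base is a ring of integers, and $\sum_{v\in\Sigma_X(T)}\log Nv$ plays the role of its degree. When the base is a variety over $L$, the Noether--Lefschetz loci have both a degree and a height. We study the following problem.

\begin{question}\label{question}
In an arbitrary smooth projective family, are these arithmetic invariants of the Noether--Lefschetz loci bounded by a power of $T$?
\end{question}

Polynomial bounds are available when the loci are special divisors on Shimura varieties. For products of two elliptic curves they follow from Cohen's estimate for the heights of the modular polynomials \cite{Coh}. For K3 surfaces, the degrees are coefficients of modular forms \cite{MP}, and intersection numbers over $\cO_L$ are estimated by Shankar, Shankar, Tang and Tayou \cite{SSTT}. For more general families over $\bC$, Urbanik \cite{Urb} estimated the degrees of Hodge loci by Hodge-theoretic methods, which do not address heights or finite places.

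The general tool for the arithmetic problem is elimination theory on a Hilbert scheme. The number of variables then grows with $T$, and the bound one obtains for the logarithmic height is exponential in a power of $T$. Lairez and Sert\"oz \cite{LS} carried this out with explicit constants for quartic surfaces. To our knowledge, no polynomial bound has appeared even for quintic surfaces in $\bP^3$.

\subsection{The main results}
We answer Question~\ref{question} affirmatively. For a single variety the result reads as follows.

\begin{theorem}\label{thm_primes}
There is a constant $C$, depending on $X$ and its model, such that for all $T\geq 2$,
\[
\sum_{v\in\Sigma_X(T)}\log Nv\leq T^C.
\]
In particular, for every $\epsilon>0$ there is $c>0$ such that, for all but $O(x^\epsilon)$ places $v$ of norm at most $x$, every effective exceptional divisor on $X_{\bar k_v}$ has degree greater than $x^c$.
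\end{theorem}

Thus, for some $c>0$ and a set of places of density one, the divisors of degree at most $(Nv)^c$ on $X_{\bar k_v}$ span a space whose dimension is exactly the Picard number of $X_{\bar L}$. The square of an elliptic curve shows that neither assertion can be improved beyond the values of the exponents (Remark~\ref{optimal}). Theorem~\ref{uniform} gives a version for $X$ varying in a family, which is linear in the height of the parameter.

Next let $S\subset\bA^m_\bQ$ be a closed subvariety carrying a smooth projective family. A \emph{Noether--Lefschetz component of level $T$} is an irreducible subvariety of $S$ that is maximal for the property that certain divisor classes of norm at most $T$ stay algebraic along it; see Definition~\ref{def_NL}. The norm is defined in \ref{norm}, and an effective divisor of degree $T$ has norm $O(T)$. No condition is put on the codimension.

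\begin{theorem}[Theorem~\ref{NLheight}]\label{thm_NL}
There is a constant $C$, depending only on the family, such that every Noether--Lefschetz component of level $T\geq2$ has degree and logarithmic height at most $T^C$.
\end{theorem}

\subsection{A result over finite fields}
For surfaces, the method also bounds the degrees of Noether--Lefschetz loci in characteristic $p$, as long as $T$ is small compared with $\sqrt p$. Here is the case of surfaces in $\bP^3$.

\begin{theorem}\label{thm_Fq}
For every $d\geq4$ there is a constant $C$ with the following property. Let $T\geq2$ and let $\bF_q$ have characteristic greater than $CT^2$. Consider the quaternary forms of degree $d$ over $\bF_q$ which define a smooth surface containing, over $\bar\bF_q$, a curve of degree at most $T$ whose class is not proportional to the hyperplane class. Their proportion among all forms of degree $d$ is at most $T^C/q$.
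\end{theorem}

All three theorems are deduced from one statement about families over finitely generated rings, Theorem~\ref{main}. We do not compute the exponents $C$, and we do not count components with multiplicities.

\subsection{The strategy of the proofs}
Elimination theory has polynomial cost when the number of variables is fixed. The difficulty is therefore to describe divisor classes of unbounded degree by a bounded number of parameters, in a way that makes sense over $\bZ$.

We reduce to surfaces and choose a Lefschetz pencil. As in the work of Poincar\'e and Lefschetz, a divisor class gives a section $\nu$ of the Jacobian fibration over $\bP^1$. If the class has norm $T$, the coordinates of $\nu$ are rational functions of degree $O(T^2)$. We lift $\nu$ to the universal vector extension, which carries a foliation transverse to the fibers. The failure of the lift to be a leaf is measured by finitely many differential forms on $\bP^1$. This is Manin's construction \cite{Man}, in the form used by Buium \cite{Bui}; see also \cite{B13}. The key point is that the poles of these forms can be bounded independently of $\nu$, of the fiber of the family, and of the characteristic. Hence all sections solve differential equations from one finite-dimensional family, and their Taylor coefficients are polynomials in a bounded number of parameters.

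The parameters that come from sections of degree $O(T^2)$ are then detected by the vanishing of Pad\'e determinants, whose degree and height are polynomial in $T$. An elimination lemma shows that, away from one small element of the base ring, every solution on a special fiber comes from a solution on the generic fiber.

Taylor expansions of leaves of foliations were used to pass between characteristic $p$ and characteristic $0$ by D.~and G.~Chudnovsky \cite{CC} and by Bost \cite{B01}. Recovering an algebraic map from a differential equation by Pad\'e approximation is also familiar from the computation of isogenies \cite{BMSS}.

\subsection*{Organization of the paper}
In \S\ref{sec_red}, we state Theorem~\ref{main} and reduce it to families of surfaces over a base that may be shrunk at will. In \S\ref{sec_manin}, we construct the differential equation and the polynomial system. Theorem~\ref{main} is proved in \S\ref{sec_proof}. Theorems~\ref{thm_primes}, \ref{thm_NL} and \ref{thm_Fq} are deduced in \S\ref{sec_app}, together with a bound for discriminants of N\'eron--Severi lattices.

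\subsection*{Notation and conventions}
Throughout, $R$ is a finitely generated ring. A \emph{family} over $R$ is a closed subscheme $X$ of a projective space over $R$ that is smooth of relative dimension $n\geq2$ with geometrically connected fibers. Its hyperplane class is $H$. Subscripts denote base change, and $\Num$ is the group of line bundles modulo numerical equivalence. A valuation ring of a field $K$ is understood to have fraction field $K$. A rational function has degree at most $N$ if it is a quotient of polynomials of degree at most $N$. Since $T\geq2$, multiplicative constants can always be absorbed into a bound $T^C$ by increasing $C$.

\numberwithin{theorem}{subsection}
\section{Specialization of divisors and a reduction to surfaces}\label{sec_red}
In \S\ref{sub_norm}, we introduce the norm of a line bundle and the size of an element of $R$. In \S\ref{sub_main}, we state the general theorem and make two reductions.

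\subsection{Norms and sizes}\label{sub_norm}
\begin{para}\label{norm}
Let $X_k$ be a geometric fiber of a family. For a line bundle $\cL$ on $X_k$, put
\[
\|\cL\|^2=\frac{2(\cL\cdot H^{n-1})^2}{H^n}-\cL^2\cdot H^{n-2}.
\]
By the Hodge index theorem, this defines a Euclidean norm on $\Num(X_k)_\bR$. It is unchanged by restriction to a smooth surface cut out by $n-2$ hyperplanes. When $n=2$, we have $|\cL\cdot\cL'|\leq\|\cL\|\,\|\cL'\|$.
\end{para}

\begin{lemma}\label{effective}
There is a constant $c$, depending only on the family, such that every effective divisor $D$ on a geometric fiber satisfies $\|\cO(D)\|\leq c\deg D$.
\end{lemma}
\begin{proof}
Choose $c_0>0$ such that $c_0H-K_{X/R}-(n-2)H$ is relatively ample. Cut $X_k$ by general hyperplanes to get a smooth surface meeting $D$ properly, say in $\sum m_i\Gamma_i$ with distinct integral curves $\Gamma_i$. By adjunction on this surface, $\Gamma_i^2\geq-2-c_0\deg\Gamma_i$. Hence
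\[
D^2\cdot H^{n-2}\geq\sum m_i^2\Gamma_i^2\geq-(c_0+2)(\deg D)^2,
\]
and $\|\cO(D)\|^2\leq(c_0+4)(\deg D)^2$.
\end{proof}

\begin{para}\label{spec}
Let $\eta:R\to K$ be a homomorphism to an algebraically closed field and let $\cO$ be a valuation ring of $K$ containing $\eta(R)$. Then $\cO$ is strictly henselian and its residue field $k$ is algebraically closed. The Picard scheme of a family is a disjoint union of projective $R$-schemes \cite[\S8.2 and \S8.4]{BLR}. By the valuative criterion, $\Pic(X_\cO)\to\Pic(X_K)$ is bijective. We obtain the specialization map
\[
\spe:\Pic(X_K)\to\Pic(X_k).
\]
We say that $\cL\in\Pic(X_k)$ \emph{lifts} if some positive power of $\cL$ is numerically equivalent to an element of the image of $\spe$.
\end{para}

\begin{para}\label{size}
The \emph{size} of a polynomial with integer coefficients is the maximum of its total degree and the logarithm of the sum of the absolute values of its coefficients. Fix generators $u_1,\dots,u_m$ of $R$. An element of $R$ has size at most $B$ if it is the value at $(u_1,\dots,u_m)$ of a polynomial of size at most $B$. In a polynomial ring over $R$, we add the variables to the list of generators.

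Size is subadditive under products. A sum of $s$ elements of size at most $B$ has size at most $B+\log s$. Hence an $s\times s$ determinant with entries of size at most $B$ has size at most $s(B+\log s)$. A fixed homomorphism of finitely generated rings multiplies sizes by at most a constant, so the choice of generators only affects constants.
\end{para}

\subsection{The general statement}\label{sub_main}
\begin{theorem}\label{main}
Let $X$ be a family of relative dimension $n$ over $R$. There is a constant $C$ with the following property. Let $T\geq2$ and let $\eta:R\to K$ be a homomorphism to an algebraically closed field. Assume that $K$ has characteristic $0$, or that $n=2$ and $K$ has characteristic greater than $CT^2$. Then there is an element $\delta\in R$ such that
\begin{enumerate}
\item $\delta$ has size at most $T^C$ and $\eta(\delta)\neq0$;
\item if $\cO$ is a valuation ring of $K$ with residue field $k$ such that $\eta(R)\subset\cO$ and $\eta(\delta)\in\cO^\times$, then every line bundle of norm at most $T$ on $X_k$ lifts.
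\end{enumerate}
\end{theorem}

The element $\delta$ depends on $\eta$, but $C$ does not.

\begin{para}\label{admissible}
Suppose that $R$ is a domain of characteristic $0$ with fraction field $F$. Call a subring $R'\subset\bar F$ an \emph{admissible extension} of $R$ if it contains $R[1/f]$ and is a finite free $R[1/f]$-module, for some nonzero $f\in R$. By generic freeness, $\bar F$ is the filtered union of the admissible extensions. Therefore finitely many objects of finite presentation over $\bar F$, with their constructible properties, spread out over an admissible extension.
\end{para}

\begin{lemma}\label{devissage}
Fix $n$. Suppose that for every family of relative dimension $n$ over a domain of characteristic $0$, Theorem~\ref{main} holds after base change to some admissible extension. Then Theorem~\ref{main} holds for all families of relative dimension $n$.
\end{lemma}
\begin{proof}
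We use noetherian induction on $R$. Every $\eta$ factors through the quotient by one of the finitely many minimal primes, so we may assume that $R$ is a domain. If $R$ has characteristic $p>0$, the theorem is vacuous for $C\geq p$. Otherwise let $R'\supset R[1/f]$ be given by the hypothesis. The homomorphisms with $\eta(f)=0$ are covered by the induction hypothesis for $R/(f)$.

Suppose $\eta(f)\neq0$. Extend $\eta$ to $R'$ and let $\delta'\in R'$ be the element provided by the theorem, of size at most $B=T^{C}$. Let $\sum a_i\lambda^i$ be the characteristic polynomial of multiplication by $\delta'$ on the free $R[1/f]$-module $R'$. The matrix of this multiplication is a polynomial of size at most $B$ in fixed matrices, so each $a_i$ has size $O(B)$. Let $i$ be minimal with $\eta(a_i)\neq0$. Apply $\eta$ to the Cayley--Hamilton identity and divide by $\eta(\delta')^i$. This gives $\eta(a_i)\in\eta(\delta')\eta(R')$.

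Choose $j=O(B)$ such that $f^ja_i$ lies in $R$ and has size $O(B)$, and put $\delta=f^{j+1}a_i$. Suppose that $\cO\supset\eta(R)$ and $\eta(\delta)\in\cO^\times$. Then $\eta(f)$ and $\eta(a_i)$ are units. Since $\cO$ is integrally closed, it contains $\eta(R')$, and so $\eta(\delta')$ is a unit as well. Thus (2) for $\delta'$ implies (2) for $\delta$.
\end{proof}

\begin{lemma}\label{surfaces}
Theorem~\ref{main} for $n=2$ implies Theorem~\ref{main} for all $n$.
\end{lemma}
\begin{proof}
Let $n>2$, so that $K$ has characteristic $0$. By Lemma~\ref{devissage} and Bertini's theorem, we may assume that $n-2$ hyperplanes cut out a family of surfaces $X'\subset X$ over $R$. We claim that the element $\delta$ for $X'$ works for $X$.

Let $\cL$ have norm at most $T$ on $X_k$. Its restriction to $X'_k$ has the same norm, so after replacing $\cL$ by a power we may assume that $\cL|_{X'_k}$ is numerically equivalent to $\spe(\cM')$ with $\cM'\in\Pic(X'_K)$. Let $\ell$ be a prime invertible in $k$. By smooth and proper base change, $c_1(\cM')$ lies in the image of
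\[
H^2(X_K,\bQ_\ell(1))\to H^2(X'_K,\bQ_\ell(1)).
\]
Descend $X_K$, $X'_K$ and $\cM'$ to a countable algebraically closed subfield of $K$ and embed it in $\bC$. The corresponding map on rational Betti cohomology is an injective morphism of Hodge structures, and its image contains $c_1(\cM')$. The preimage is a Hodge class, hence algebraic by the Lefschetz $(1,1)$ theorem. N\'eron--Severi groups do not change under extension of algebraically closed fields. So, after taking powers again, $\cM'$ is numerically equivalent to $\cM|_{X'_K}$ with $\cM\in\Pic(X_K)$. Now $\cL\otimes\spe(\cM)^{-1}$ has norm $0$ on $X'_k$, hence on $X_k$, and is numerically trivial.
\end{proof}

\section{Sections of a Jacobian fibration and a differential equation of Manin}\label{sec_manin}
In this section, $X$ is a family of surfaces over a domain $R$ of characteristic $0$ with fraction field $F$. We make finitely many constructions over $\bar F$ and replace $R$ by an admissible extension over which they spread out. None of them depends on $T$. In \S\ref{sub_pencil}, we translate line bundles into sections of a Jacobian fibration. In \S\ref{sub_ode}, we show that these sections solve a finite-dimensional family of differential equations. The resulting polynomial system is described in \S\ref{sub_system}. The letter $k$ denotes any algebraically closed field equipped with a homomorphism $R\to k$.

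\subsection{The Jacobian of a pencil}\label{sub_pencil}
\begin{para}\label{pencil}
Choose a Lefschetz pencil in $|3H|$ on $X_{\bar F}$ \cite[Exp.~XVII]{SGA7}. Its members are connected and have at most one singular point, which is a node. They are all integral. Indeed, a reducible member would be $C_1+C_2$ with $C_1\cdot C_2=1$. Then $C_i^2=3H\cdot C_i-1\geq2$, which contradicts the Hodge index inequality $C_1^2C_2^2\leq(C_1\cdot C_2)^2$.

After spreading out, we have the blow-up $Y\to X$ along disjoint sections and a flat projective morphism $\pi:Y\to\bP^1_R$ whose geometric fibers are integral curves of arithmetic genus $g$. Fix an exceptional divisor $\Gamma$; it is a section of $\pi$. The degree zero part $J$ of $\Pic_{Y/\bP^1_R}$ is a smooth separated group scheme of finite type over $\bP^1_R$, and there is a universal line bundle $\cU$ on $Y\times_{\bP^1}J$ \cite[\S8.2 and \S9.3]{BLR}.

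Let $t$ be a coordinate on $\bP^1$. A line bundle on $Y_k$ of degree $0$ on the fibers defines a section $\bP^1_k\to J_k$. Since $Y_k$ is smooth, every element of $J(k(t))$ arises in this way, and in particular extends to a section. Since the fibers of $\pi$ are integral, two line bundles define the same element of $J(k(t))$ if and only if they differ by a power of $\pi^*\cO(1)$. For $\cL\in\Pic(X_k)$, we write $\nu_\cL$ for the section defined by
\[
\cL_Y(-d\Gamma),\qquad d=3\,\cL\cdot H,
\]
where $\cL_Y$ is the pullback of $\cL$ to $Y_k$.
\end{para}

\begin{para}\label{data}
Let $\Theta$ be the inverse of the determinant of cohomology of $\cU((g-1)\Gamma)$ along $Y\times_{\bP^1}J\to J$. On the abelian variety $J_{\bar F(t)}$ this is the line bundle of a theta divisor, so $\Theta^{3}$ is very ample there.

Let $E$ be the universal vector extension of $J_{\bar F(t)}$. It is a $\bG_a^g$-torsor over $J_{\bar F(t)}$. We use the following standard fact: for an abelian variety over a field of characteristic $0$, every derivation of the field extends to a derivation of the structure sheaf of the universal vector extension (see \cite{MM}, \cite{Bui}, or the exposition in \cite{B13}). Let $\partial_0$ be such an extension of $d/dt$ and let $\partial_1,\dots,\partial_{2g}$ be a basis of invariant vector fields on $E$. These derivations are dual to a basis $dt,\theta_1,\dots,\theta_{2g}$ of $\Omega^1_{E/\bar F}$.

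After translating $t$ and spreading out, we obtain a monic polynomial $h\in R[t]$ with $h(0)\in R^\times$ and the following data over $U=\Spec R[t,1/h]$:
\begin{enumerate}
\item $J_U$ is an abelian scheme, and sections $\sigma_0,\dots,\sigma_r$ of $\Theta^3$ over $J_U$, with $r\geq1$, define a closed immersion $J_U\to\bP^r_U$;
\item $E_U\to J_U$ is a $\bG_a^g$-torsor, and $\Omega^1_{E_U/R}$ is free with basis $dt,\theta_1,\dots,\theta_{2g}$ and dual basis $\partial_0,\dots,\partial_{2g}$.
\end{enumerate}
\end{para}

\begin{para}\label{rigid}
We also need to normalize line bundles within their algebraic equivalence class. Let $J_0$ be the fiber of $J$ at $t=0$ and let $P$ be the Picard variety of $X_{\bar F}$. The restriction map $P\to J_{0,\bar F}$ has finite kernel by the Lefschetz hyperplane theorem. Choose an abelian subvariety $P'$ of $J_{0,\bar F}$ complementary to the image. After spreading out, we have an abelian scheme $P$ with a homomorphism $P\to\Pic_{X/R}$, and an abelian subscheme $P'\subset J_0$, such that
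\[
P\times P'\to J_0
\]
is finite and surjective. We may also assume that $h^1(X_k,\cO_{X_k})=\dim P_k$ for all $k$. As $P_k\to\Pic_{X_k}$ has finite kernel, $P(k)$ then maps onto $\Pic^0(X_k)$.
\end{para}

\begin{lemma}\label{countable}
Every line bundle on $X_k$ is algebraically equivalent to a line bundle $\cL$ with $\nu_\cL(0)\in P'(k)$. The set of sections $\nu$ of $J_k$ with $\nu(0)\in P'(k)$ is countable.
\end{lemma}
\begin{proof}
The first assertion follows from the surjectivity of $P\times P'\to J_0$. The quotient of $J(k(t))$ by the image of $P(k)$ is a subquotient of $\NS(Y_k)$, so it is countable. Since $P\times P'\to J_0$ is finite, each coset contains only finitely many sections with $\nu(0)\in P'(k)$.
\end{proof}

\subsection{Uniform bounds for poles}\label{sub_ode}
\begin{para}\label{poles}
Let $Z\subset\bP^1_R$ be the relative effective Cartier divisor $\{h=0\}+\{\infty\}$, whose complement is $U$. If $V$ is a scheme of finite type over $\bP^1_R$ and $\cG$ is a quasi-coherent sheaf on $V$, then
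\begin{equation}\label{colimit}
H^i(V_U,\cG)=\varinjlim_e H^i(V,\cG(eZ)),
\end{equation}
because $V_U\to V$ is affine and cohomology on a noetherian scheme commutes with filtered colimits.

Apply \eqref{colimit} to the class of $E_U$ in $H^1(J_U,\cO)^{g}$. For some $e_0\geq0$, the torsor $E_U$ extends to a torsor $E\to J$ under the vector bundle $\cO_J(e_0Z)^{g}$. The scheme $E$ is of finite type over $\bP^1_R$. Applying \eqref{colimit} with $i=0$, we find $e\geq0$ such that
\[
\sigma_a\in H^0(J,\Theta^3(eZ)),\qquad \theta_j\in H^0(E,\Omega^1_{E/R}(eZ))
\]
for all $a$ and $j$. We fix such extensions.
\end{para}

\begin{lemma}\label{degree}
There is a constant $c_1$, independent of $k$, with the following property. Let $T\geq2$, let $\cL\in\Pic(X_k)$ have norm at most $T$, and suppose that $\sigma_i$ does not vanish at $\nu_\cL(0)$. Then the rational functions $(\sigma_a/\sigma_i)\circ\nu_\cL$ have degree at most $c_1T^2$.
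\end{lemma}
\begin{proof}
Put $\cM=\cL_Y((g-1-d)\Gamma)$. The complex $R\pi_*\cM$ on $\bP^1_k$ has rank $0$. Its determinant is therefore unchanged if $\cM$ is twisted by a power of $\pi^*\cO(1)$, and has degree $\chi(Y_k,\cM)$. The determinant of cohomology commutes with base change, so Riemann--Roch gives
\[
-\deg\nu_\cL^*\Theta=\chi(Y_k,\cM)=\chi(\cO_{X_k})+\tfrac12\left(\cL^2-\cL\cdot K_{X_k}-(g-1-d)^2+(g-1-d)\right).
\]
The numbers $\chi(\cO_{X_k})$, $\|K_{X_k}\|$ and $\|H\|$ do not depend on $k$. By \ref{norm}, the right side is $O(T^2)$. The functions in question are ratios of sections of $\nu_\cL^*\Theta^3(eZ)$, a line bundle of degree $O(T^2)$ on $\bP^1_k$.
\end{proof}

The next lemma is the source of the bounded number of parameters. Note that the degree of the section plays no role in it.

\begin{lemma}\label{ode}
Put $e_1=e(\deg h+1)$. Every section $\nu:\bP^1_k\to J_k$ has a lift $\tilde\nu:\bP^1_k\to E_k$, and there are polynomials $w_1,\dots,w_{2g}\in k[t]$ of degree at most $e_1$ such that
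\[
\tilde\nu^*\theta_j=\frac{w_j(t)}{h(t)^e}\,dt.
\]
\end{lemma}
\begin{proof}
The pullback $\nu^*E$ is a torsor under $\cO(e_0Z)^g$ on $\bP^1_k$. It is trivial since $H^1(\bP^1_k,\cO(e_0Z))=0$, so a lift exists. The form $\tilde\nu^*\theta_j$ is a global section of $\Omega^1_{\bP^1_k}(eZ)$, and all such sections have the stated shape.
\end{proof}

\subsection{A polynomial system in a bounded number of variables}\label{sub_system}
\begin{para}\label{chart}
Fix $i\in\{0,\dots,r\}$. The open subset $J^{(i)}=\{\sigma_i\neq0\}$ of $J_U$ is a closed subscheme of $\bA^r_U$. Denote its coordinates $\sigma_a/\sigma_i$ ($a\neq i$) by $\phi_1,\dots,\phi_r$. It is defined by finitely many polynomials in $R[t,\phi_1,\dots,\phi_r]$. Let $b\geq2$ bound their total degrees, for all $i$. For an integer $N\geq2$, put
\[
M_0=b(rN+1)+1,\qquad M=M_0+N.
\]
Thus $M_0>2N$ and $M=O(N)$.

Let $\cS_N(k)$ be the set of sections $\nu$ of $J_k$ such that $\nu(0)$ lies in $P'\cap J^{(i)}$ and each $\phi_a\circ\nu$ has degree at most $N$. For such a section, write $\phi_a\circ\nu=\sum_l x_{a,l}t^l$ and put
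\[
\operatorname{jet}(\nu)=(M!\,x_{a,l})_{1\leq a\leq r,\ 0\leq l<M_0}\in k^{rM_0}.
\]
\end{para}

\begin{proposition}\label{system}
There are an integer $s$ and a constant $c_2$ with the following property. For every $N\geq2$, there are a subset $\cF$ of $R[y_1,\dots,y_s]$ and a tuple $\kappa$ of $rM_0$ elements of $R[y_1,\dots,y_s]$, all of size at most $c_2N^3$, such that whenever $M!\neq0$ in $k$, the zero set $V(k)\subset k^s$ of $\cF$ satisfies
\[
\kappa(V(k))=\operatorname{jet}(\cS_N(k)).
\]
Moreover, this set is finite.
\end{proposition}
\begin{proof}
The preimage of $J^{(i)}$ in $E_U$ is affine; call it $\Spec A_0$. Adjoin variables $w_{j,l}$ for $1\leq j\leq2g$ and $0\leq l\leq e_1$, and call the resulting ring $A$. Define an $R$-linear derivation of $A$, killing the $w_{j,l}$, by
\[
\partial=\partial_0+h(t)^{-e}\sum_{j,l}w_{j,l}\,t^l\,\partial_j.
\]
Note that $\partial t=1$. Choose a surjection $R[y_1,\dots,y_s]\to A$ such that $t,\phi_1,\dots,\phi_r$ are images of variables, which we denote by the same letters. Lift $\partial$ to an $R$-linear derivation of $R[y]$, also denoted $\partial$. These choices do not depend on $N$.

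One application of $\partial$ to a polynomial of degree $D$ raises the degree by $O(1)$ and multiplies the sum of the absolute values of the coefficients by $O(D)$. Here we represent everything by polynomials over $\bZ$ as in \ref{size}. Hence the elements
\[
\kappa_{a,l}=\frac{M!}{l!}\,\partial^l\phi_a\in R[y],\qquad 0\leq l<M,
\]
have size $O(M\log M)$. Let $\kappa$ be the tuple of those with $l<M_0$. Let $\cF$ consist of
\begin{enumerate}
\item[(a)] fixed generators of the kernel of $R[y]\to A$;
\item[(b)] the element $t$, and fixed polynomials in the $\phi_a$ that define $P'\cap J^{(i)}$ in the fiber $t=0$;
\item[(c)] for each $a$, all minors of order $N+1$ of the matrix $(\kappa_{a,l-j})_{N<l<M,\ 0\leq j\leq N}$.
\end{enumerate}
All of these have size $O(N^2\log N)$.

A zero $y\in k^s$ of (a) and (b) is a $k$-point of $\Spec A$. Since $M!\neq0$ in $k$, the Leibniz rule shows that
\[
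\gamma_y:A\to k[t]/(t^M),\qquad \gamma_y(f)=\sum_{l<M}(\partial^lf)(y)\,\frac{t^l}{l!},
\]
is a homomorphism of $R[t]$-algebras. The coefficient of $t^l$ in $\gamma_y(\phi_a)$ is $\kappa_{a,l}(y)/M!$. So the minors (c) vanish at $y$ if and only if, for each $a$, there are $p_a,q_a\in k[t]$ of degree at most $N$ with
\begin{equation}\label{pade}
q_a\neq0,\qquad q_a\,\gamma_y(\phi_a)\equiv p_a\pmod{t^M}.
\end{equation}

Let $\nu\in\cS_N(k)$ and take $\tilde\nu$ and $w_j$ as in Lemma~\ref{ode}. Define $\gamma:A\to k[[t]]$ by pulling back along $\tilde\nu$ on $A_0$ and by sending $w_{j,l}$ to the coefficient of $t^l$ in $w_j$. For $f\in A_0$ we have $df=(\partial_0f)\,dt+\sum_j(\partial_jf)\,\theta_j$. Pulling back this identity shows that $\gamma\circ\partial=\frac{d}{dt}\circ\gamma$. Let $y$ be the point obtained from $\gamma$ by setting $t=0$. It is a zero of (a) and (b), and Taylor's formula gives $\gamma\equiv\gamma_y\pmod{t^M}$. Since $\gamma(\phi_a)=\phi_a\circ\nu$ has degree at most $N$, condition \eqref{pade} holds. Thus $y\in V(k)$ and $\kappa(y)=\operatorname{jet}(\nu)$.

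Conversely, let $y\in V(k)$ and put $\rho_a=p_a/q_a$, with $p_a,q_a$ as in \eqref{pade}. Since $q_a$ vanishes to order at most $N$ at $0$, the function $\rho_a$ is regular at $0$ and
\[
\rho_a\equiv\gamma_y(\phi_a)\pmod{t^{M_0}}.
\]
Let $G$ be one of the defining polynomials of $J^{(i)}$. As $G(t,\phi_1,\dots,\phi_r)=0$ in $A$, the function $G(t,\rho_1,\dots,\rho_r)$ vanishes to order at least $M_0$ at $0$. Its product with $(q_1\cdots q_r)^b$ is a polynomial of degree at most $b+brN<M_0$. It is therefore zero. So $(\rho_1,\dots,\rho_r)$ is a $k(t)$-point of $J^{(i)}$, which extends to a section $\nu$ by \ref{pencil}. By (b), $\nu\in\cS_N(k)$, and $\operatorname{jet}(\nu)=\kappa(y)$.

To prove finiteness, we may enlarge $k$ and assume that it is uncountable. The set $\kappa(V(k))$ is constructible, and it is countable by Lemma~\ref{countable}. Hence it is finite.
\end{proof}

\section{The proof of the main theorem}\label{sec_proof}
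In \S\ref{sub_elim}, we show that a finite set defined by a system in a bounded number of variables specializes well outside one element of polynomial size. In \S\ref{sub_pf}, we apply this to Proposition~\ref{system}.

\subsection{An elimination lemma}\label{sub_elim}
\begin{para}\label{hermann}
We use Hermann's bound (\cite{Her}; see \cite[\S3]{Asch} for a proof). Let $f,F_1,\dots,F_j$ be polynomials of degree at most $D\geq1$ in $s$ variables over a field. If $f$ lies in the ideal generated by the $F_i$, then $f=\sum A_iF_i$ with $\deg A_i\leq(2jD)^{2^s}$. For fixed $s$ this is polynomial in $j$ and $D$.
\end{para}

For zero-dimensional systems over $\bZ$, an explicit result of the following kind is due to D'Andrea, Ostafe, Shparlinski and Sombra \cite{DOSS}. We need to allow parameters and zero sets of positive dimension.

\begin{lemma}\label{elim}
For every $s\geq1$ there is a constant $C$ with the following property. Let $B\geq2$. Let $\cF$ be a subset of $R[y_1,\dots,y_s]$ and let $\kappa=(\kappa_j)$ be a tuple of at most $B$ elements of $R[y_1,\dots,y_s]$, all of size at most $B$. Let $\eta:R\to K$ be a homomorphism to an algebraically closed field, and suppose that $\kappa$ takes finitely many values on the zero set $V(K)$ of $\cF$. Then there is $\delta\in R$ such that
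\begin{enumerate}
\item $\delta$ has size at most $B^C$ and $\eta(\delta)\neq0$;
\item if $\cO$ is a valuation ring of $K$ with residue field $k$ such that $\eta(R)\subset\cO$ and $\eta(\delta)\in\cO^\times$, then every element of $\kappa(V(k))$ is the reduction of an element of $\kappa(V(K))$ with coordinates in $\cO$.
\end{enumerate}
\end{lemma}
\begin{proof}
Implied constants depend only on $s$. Choose $F_1,\dots,F_{j_0}\in\cF$ whose images span the same $K$-vector space as the image of $\cF$. We can take $j_0\leq(B+1)^s$. Replacing $\cF$ by this subset does not change $V(K)$ and can only enlarge $V(k)$. We omit $\eta$ from the notation when working over $K$.

Let $z$ be a new variable and put $G=\sum_j\kappa_jz^j\in R[z,y]$. Let $g_1,\dots,g_\mu\in K[z]$ be the distinct values of $G$ on $V(K)$. Since $\kappa$ is constant on each irreducible component of $V(K)$, B\'ezout's inequality gives $\mu\leq B^s$.

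Let $I\subset K(z)[y]$ be the ideal generated by the $F_i$, and put $\Pi=\prod_i(G-g_i)$. Each coefficient of $\Pi$ with respect to $z$ vanishes on $V(K)$, so $\Pi$ lies in the radical of $I$. With one more variable $w$, we get $1\in(F_1,\dots,F_{j_0},1-w\Pi)$. Applying \ref{hermann} and substituting $w=1/\Pi$ (if $\Pi\neq0$) shows that $\Pi^\lambda\in I$ for some $\lambda\leq B^{O(1)}$.

The polynomials $Q\in K(z)[x]$ with $Q(G)\in I$ form an ideal, which contains $\prod_i(x-g_i)^\lambda$. Its monic generator therefore has the form
\[
Q=\prod_i(x-g_i)^{\lambda_i}=x^q+\sum_{j<q}a_jx^j,\qquad q\leq B^{O(1)}.
\]
By \ref{hermann} again, there are $A_i\in K(z)[y]$ of degree at most $B^{O(1)}$ such that
\begin{equation}\label{linear}
G^q+\sum_{j<q}a_jG^j=\sum_iA_iF_i.
\end{equation}
Compare coefficients of the monomials in $y$, and regard \eqref{linear} as a linear system over $K(z)$ whose unknowns are the $a_j$ and the coefficients of the $A_i$. It has at most $B^{O(1)}$ equations and unknowns, and its coefficients are images of elements of $R[z]$ of size at most $B^{O(1)}$. All solutions have the same $a_j$, because $Q$ is the only monic polynomial of degree $q$ in the ideal it generates.

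Let $\Delta\in R[z]$ be a minor of the coefficient matrix of maximal order such that $\eta(\Delta)\neq0$, with $\Delta=1$ if the rank is $0$. By Cramer's rule, there is a solution with all entries in $\eta(\Delta)^{-1}\eta(R[z])$. Let $\delta\in R$ be a coefficient of $\Delta$ with $\eta(\delta)\neq0$. By \ref{size}, it has size at most $B^{O(1)}$.

Now let $\cO$ be as in (2), and let $\cO_z\subset K(z)$ be the ring of the Gauss extension of its valuation. The residue field of $\cO_z$ is $k(z)$, and $\eta(\Delta)$ is a unit in $\cO_z$. So \eqref{linear} holds with coefficients in $\cO_z$. In particular the roots of $Q$ are integral over $\cO_z$, which means that $g_i\in\cO[z]$ whenever $\lambda_i>0$. Reduce \eqref{linear} and evaluate it at a point $y\in V(k)$. We get
\[
\prod_{i:\lambda_i>0}\bigl(G(z,y)-\bar g_i(z)\bigr)^{\lambda_i}=0\quad\text{in }k(z).
\]
Hence $G(z,y)=\bar g_i(z)$ for some $i$. Comparing coefficients of the powers of $z$ proves (2).
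\end{proof}

\subsection{Lifting line bundles}\label{sub_pf}
\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{devissage} and \ref{surfaces}, we may assume that we are in the situation of \S\ref{sec_manin}. Put $N=\max(2,\lceil c_1T^2\rceil)$ with $c_1$ as in Lemma~\ref{degree}, and define $M_0$ and $M$ as in \ref{chart}. Then $M=O(T^2)$, so $M!\neq0$ in $K$ if $C$ is large enough. For each $i\in\{0,\dots,r\}$, Lemma~\ref{elim} applies to the system of Proposition~\ref{system} with $B=O(N^3)$ and gives an element $\delta_i$. Put
\[
\delta=M!\,\delta_0\cdots\delta_r.
\]
This element satisfies (1), with an exponent independent of $\eta$ and $T$.

Let $\cO$ be as in (2). Then $M!$ and all $\eta(\delta_i)$ are units in $\cO$. Let $\cL$ be a line bundle of norm at most $T$ on $X_k$. By Lemma~\ref{countable}, we may assume that $\nu=\nu_\cL$ satisfies $\nu(0)\in P'(k)$. Choose $i$ with $\nu(0)\in J^{(i)}$. By Lemma~\ref{degree}, $\nu\in\cS_N(k)$. Proposition~\ref{system}, applied over both $k$ and $K$, and Lemma~\ref{elim} give a section $\nu_0\in\cS_N(K)$ with the following property: for each $a$, the first $M_0$ Taylor coefficients of $\phi_a\circ\nu_0$ lie in $\cO$ and reduce to those of $\phi_a\circ\nu$.

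We claim that $\nu_0$ reduces to $\nu$. Write $\phi_a\circ\nu_0=p/q$ with $p,q\in K[t]$ of degree at most $N$, scaled so that $q\in\cO[t]$ and $\bar q\neq0$. Since $p=q\cdot(\phi_a\circ\nu_0)$ and $N<M_0$, we have $p\in\cO[t]$ and
\[
\bar q\cdot(\phi_a\circ\nu)\equiv\bar p\pmod{t^{M_0}}.
\]
Write $\phi_a\circ\nu=p_1/q_1$ with $p_1,q_1\in k[t]$ of degree at most $N$. The polynomial $\bar qp_1-\bar pq_1$ has degree at most $2N<M_0$ and is divisible by $t^{M_0}$, so it is zero. Let $\cO_t\subset K(t)$ be the Gauss valuation ring, that is, the local ring of $\bP^1_\cO$ at the generic point of $\bP^1_k$. The monic polynomial $h$ is a unit in $\cO_t$. We have shown that $\nu_0$ extends to an $\cO_t$-point of $J^{(i)}$ whose reduction is $\nu\in J(k(t))$. This proves the claim.

By \ref{pencil}, $\nu_0$ is defined by a line bundle $\cM$ on $Y_K$ of degree $0$ on the fibers. By \ref{spec}, $\cM$ extends to $Y_\cO$. The extension defines a second $\cO_t$-point of $J$ extending $\nu_0$, whose reduction is the section defined by $\spe(\cM)$. Since $J$ is separated, the two points agree. Thus $\spe(\cM)$ and $\cL_Y(-d\Gamma)$ define the same section, and they differ by a power of $\pi^*\cO(1)$. As $\Gamma$ and $\pi^*\cO(1)$ are defined over $R$, the bundle $\cL_Y$ lies in the image of $\spe$. Finally, over both $K$ and $k$, the Picard group of $Y$ is the direct sum of that of $X$ and the free group on the exceptional divisors, and $\spe$ respects this decomposition. Hence $\cL$ lifts.
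\end{proof}

\section{Applications}\label{sec_app}
We apply Theorem~\ref{main} to three kinds of points $\eta$: points over number fields in \S\ref{sub_primes}, generic points of subvarieties in \S\ref{sub_NL}, and generic points in characteristic $p$ in \S\ref{sub_Fq}.

\subsection{Reductions of varieties over number fields}\label{sub_primes}
\begin{para}
Let $X$ be a family over $R$ and let $\eta:R\to L$ be a homomorphism to a number field. Write $\operatorname{ht}(\eta)$ for the absolute logarithmic Weil height of $(\eta(u_1),\dots,\eta(u_m))\in\bA^m(L)$. Let $\Sigma_\eta(T)$ be the set of finite places $v$ of $L$ such that $\eta(R)$ is $v$-integral and $X_{\bar k_v}$ has a line bundle of norm at most $T$ that does not lift to $X_{\bar L}$.
\end{para}

\begin{theorem}\label{uniform}
There is a constant $C$, depending only on the family and the generators of $R$, such that for all $L$, $\eta$ and $T\geq2$,
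\[
\frac1{[L:\bQ]}\sum_{v\in\Sigma_\eta(T)}\log Nv\leq T^C\,(1+\operatorname{ht}(\eta)).
\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{main} with $K=\bar L$. The nonzero number $\eta(\delta)\in L$ has positive valuation at every $v\in\Sigma_\eta(T)$. So the left side is at most the Weil height of $\eta(\delta)$. Since $\delta$ has size at most $T^C$, this height is at most $T^C+T^C\operatorname{ht}(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_primes}]
Apply Theorem~\ref{uniform} to the given model and use Lemma~\ref{effective}. For the second assertion, note that $\#\Sigma_X(T)\leq T^C/\log2$ and take $T=x^{\epsilon/C}$.
\end{proof}

\begin{corollary}\label{discriminant}
Let $X$ be a surface as in Theorem~\ref{thm_primes}. There is a constant $C$ such that, for all $D\geq2$, the places $v$ at which the geometric Picard number increases and $|\disc\Num(X_{\bar k_v})|\leq D$ satisfy $\sum_v\log Nv\leq D^C$.
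\end{corollary}
\begin{proof}
The form $\|\cdot\|^2$ is obtained from the intersection form by changing its sign on $H^\perp$. So the Euclidean lattice $\Num(X_{\bar k_v})$ has covolume at most $\sqrt D$. Its rank is at most $b_2(X)$. Its nonzero vectors have norm at least $(H^2)^{-1/2}$, because $H^2\|\cL\|^2$ is an integer. By Minkowski's second theorem, its last successive minimum is $O(\sqrt D)$. Thus the classes of norm $O(\sqrt D)$ span $\Num(X_{\bar k_v})_\bQ$, and one of them does not lift. Now apply Theorem~\ref{uniform}.
\end{proof}

\begin{rem}\label{optimal}
Let $A$ be an elliptic curve over $\bQ$ without complex multiplication. Let $X=A\times A$, with $F_1=A\times\{0\}$, $F_2=\{0\}\times A$ and $H=3(F_1+F_2)$. At a good prime $p$, let $\Phi$ be the graph of Frobenius. The class $\Phi-F_1-pF_2$ is orthogonal to $H$ and has norm $\sqrt{2p}$. It does not lift, since Frobenius is not multiplication by an integer. By Riemann--Roch, it becomes effective after adding $O(\sqrt p)$ copies of $H$. Hence every good prime $p$ has an effective exceptional divisor of degree $O(\sqrt p)$, and the sum in Theorem~\ref{thm_primes} is $\gg T^2$ for large $T$.
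\end{rem}

\subsection{Noether--Lefschetz components}\label{sub_NL}
Let $X$ be a family over $R$ and let $S=\Spec(R\otimes\bQ)$, embedded in $\bA^m_\bQ$ by the generators of $R$. Every family over an affine variety over a number field spreads out to one of this form.

\begin{defn}\label{def_NL}
An irreducible closed subset $W\subset S$ is a \emph{Noether--Lefschetz component of level $T$} if the following holds. Let $W'\subset S$ be an irreducible closed subset strictly containing $W$, let $K$ be an algebraic closure of its function field, and let $\cO$ be a valuation ring of $K$ centered at the generic point of $W$, with residue field $k$. Then some line bundle of norm at most $T$ on $X_k$ does not lift to $X_K$.
\end{defn}

In other words, the classes of norm at most $T$ on the general fiber over $W$ cannot all be deformed along a larger subvariety. We take the height of $W$ in the sense of \cite{KPS}, where it is defined through the Chow form.

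\begin{theorem}\label{NLheight}
There is a constant $C$ such that every Noether--Lefschetz component $W$ of level $T\geq2$ is an irreducible component of the zero set in $\bA^m_\bQ$ of a collection of integer polynomials of size at most $T^C$. After increasing $C$, the degree and the height of $W$ are at most $T^C$.
\end{theorem}
\begin{proof}
Take $C$ as in Theorem~\ref{main}, large enough that $S$ is defined by polynomials of size at most $2^C$. Let $\cF$ be the set of all integer polynomials of size at most $T^C$ that vanish on $W$. Let $W'\subset S$ be an irreducible component of their zero set containing $W$, and suppose that $W'\neq W$. Apply Theorem~\ref{main} to a geometric generic point $\eta:R\to K$ of $W'$. We get an element $\delta$ that does not vanish on $W'$. Choose a valuation ring $\cO$ of $K$ centered at the generic point of $W$. By Definition~\ref{def_NL}, $\eta(\delta)$ is not a unit in $\cO$. So $\delta$ vanishes on $W$ and is represented by an element of $\cF$, a contradiction.

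By the geometric and arithmetic B\'ezout inequalities \cite[\S2.2]{KPS}, the irreducible components of the zero set in $\bA^m$ of integer polynomials of size at most $B\geq1$ have total degree at most $B^m$ and total height $O_m(B^{m+1})$. This gives the last assertion.
\end{proof}

\subsection{Surfaces over finite fields}\label{sub_Fq}
\begin{proof}[Proof of Theorem~\ref{thm_Fq}]
Let $R$ be the ring of integer polynomials in the coefficients of a quaternary form of degree $d$, with the discriminant inverted, and let $X$ be the universal smooth surface over $R$. By Lemma~\ref{effective}, curves of degree at most $T$ have norm at most $cT$, and we may take $c\geq1$. Let $p$ be the characteristic of $\bF_q$ and let $\eta:R\to K$ be a geometric generic point of $\Spec(R/p)$. By the Noether--Lefschetz theorem in arbitrary characteristic \cite[Exp.~XIX]{SGA7}, the generic surface $X_K$ of degree $d\geq4$ has Picard number $1$.

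Apply Theorem~\ref{main} with $cT$ in place of $T$. After multiplying $\delta$ by a power of the discriminant and reducing modulo $p$, we get a nonzero polynomial $\bar\delta$ over $\bF_p$ of degree at most $T^C$ in the coefficients of the form. Suppose that a form over $\bF_q$ defines a smooth surface and that $\bar\delta$ does not vanish at it. Take a valuation ring of $K$ centered at the corresponding closed point of $\Spec(R/p)$. By Theorem~\ref{main}, every curve of degree at most $T$ on the geometric fiber has a class that lifts, and is therefore proportional to $H$. So the forms counted in the theorem are zeros of $\bar\delta$. A nonzero polynomial of degree at most $T^C$ vanishes on a proportion at most $T^C/q$ of the $\bF_q$-points of affine space.
\end{proof}

\end{document}
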